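# Collapsing ptykes: well-ordering principles and iterated reflection for full second-order arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define a collapsing operation Θ on Girard's ptykes of every finite level. At level n, preservation of well-foundedness by Θ is equivalent to the existence of βₙ-models. In particular, Π¹₂-comprehension is equivalent to a well-ordering principle. Iterating Θ on one explicit ptyx gives primitive recursive notations for the proof-theoretic ordinal of each Π¹ₙ-CA₀ and of full second-order arithmetic Z₂. It follows that the Π⁰₁ theorems of these theories are exactly those obtained by iterating consistency along the notations.

## 1. Introduction

Cordón-Franco, Fernández-Duque, Joosten and Lara-Martín [5] characterized ATR₀ by transfinite reflection. Their stated aim was a Π⁰₁ ordinal analysis of second-order theories, in the sense of Schmerl and Beklemishev [13, 2], together with semi-finitary consistency proofs. We obtain both for all of second-order arithmetic, by first characterizing its fragments through well-ordering principles.

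### Previous results

*Reflection.* Beklemishev and Pakhomov [3] analysed predicative theories by iterated reflection. Pakhomov and Lazar [10] recently reached bar induction and the Bachmann–Howard ordinal, which is still below Π¹₁-CA₀.

*Well-ordering principles.* Freund [6] proved a conjecture of Rathjen and Montalbán: Π¹₁-comprehension is equivalent to a collapsing principle for dilators. Freund and Rathjen [8] extended this to iterated Π¹₁-comprehension. At the next type level, Freund [7] characterized Π¹₂-*induction*, naming Π¹₂-comprehension as a motivation. I know of no such characterization of Π¹₂-comprehension or of any higher level.

*Ordinal analysis.* Rathjen [11] and Arai analysed theories at the level of Π¹₂-comprehension. Arai's preprint [1] treats Π_N-collection, and so reaches the strength of Z₂, by infinitary cut elimination. Towsner [15] gave a cut elimination for Z₂, and notations with bound variables for theories below Π¹₂-CA₀. The analysis here does not rely on these results and uses no infinitary proof system.

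### Results

Section 2 defines categories $\mathcal K_0\subseteq\mathcal K_1\subseteq\cdots$ and their *good* objects. The good objects of $\mathcal K_1$ are the well-orders, and those of $\mathcal K_2$ are the dilators. Good objects of $\mathcal K_{n+1}$ are functors that send good objects of $\mathcal K_n$ to well-orders. We write $0$ for the empty object. For each $n\ge1$, Section 3 defines a computable operation $\Theta:\mathcal K_{n+1}\to\mathcal K_{n+1}$.

**Theorem A.** For each $n\ge1$ the following are equivalent over ACA₀.

1. Every set belongs to a countable coded $\beta_n$-model.
2. If $H\in\mathcal K_{n+1}$ is good, then $\Theta H$ is good.
3. If $H\in\mathcal K_{n+1}$ is good, then $(\Theta H)(0)$ is a well-order.

For $n=2$, each is equivalent to Π¹₂-comprehension.

The case $n=1$ is a form of Freund's theorem. The cases $n\ge2$ are new.

Because the categories are cumulative, an object can be applied to itself. Define $H_n\in\mathcal K_{n+1}$ and linear orders $O_{n,m}$ by
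$$H_n(G)=\omega^{(G(G)+1)\cdot\omega}\quad(G\in\mathcal K_n),\qquad O_{n,m}=(\Theta^mH_n)(0).$$
These orders are primitive recursive, uniformly in $n$ and $m$. Their definition mentions neither formulas nor proofs. Below, "elementary" means Kalmár elementary, and $|T|$ is the proof-theoretic ordinal of $T$.

**Theorem B.** Let $n\ge1$.

1. For each $m$, Π¹ₙ-CA₀ proves that $O_{n,m}$ is a well-order.
2. Suppose Π¹ₙ-CA₀ proves that an elementary tree $W\subseteq\mathbb N^{<\omega}$ has no infinite branch. Then there are $m$ and a primitive recursive $r:W\to O_{n,m}$ that strictly decreases under extension of nodes, provably in PRA.

Consequently
$$|\Pi^1_n\text{-CA}_0|=\sup_m\operatorname{otp}(O_{n,m}),\qquad |\mathrm Z_2|=\sup_{n,m}\operatorname{otp}(O_{n,m}).$$

For the next theorem, let $T$ be Π¹ₙ-CA₀ with $O=\sum_mO_{n,m}$, or let $T$ be Z₂ with $O$ the ω-sum of all the $O_{n,m}$. For $k=1,2$ and $\alpha\in O$, consider the usual progression of uniform reflection:
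$$\mathrm{PRA}^k_\alpha=\mathrm{PRA}+\{\mathrm{RFN}_{\Pi^0_k}(\mathrm{PRA}^k_\beta):\beta<\alpha\}.$$
For $k=1$ this is Turing's progression of iterated consistency.

**Theorem C.**

1. $T$ and $\bigcup_{\alpha\in O}\mathrm{PRA}^k_\alpha$ have the same $\Pi^0_k$ theorems. No proper initial segment of $O$ suffices.
2. PRA, together with the scheme that $O$ has no infinite primitive recursive descending sequence (parameters allowed), proves the consistency of $T$.

### Cited facts and borrowed ideas

Strong Σ¹ₙ dependent choice is the scheme
$$\exists Z\,\forall i\,\forall Y\,\big(\eta(i,(Z)^i,Y)\to\eta(i,(Z)^i,(Z)_i)\big),\qquad\eta\in\Sigma^1_n,$$
where $(Z)^i$ is the join of the columns $(Z)_j$ with $j<i$. We use two facts from Simpson [14, §§VII.6–7].

* Over ACA₀, this scheme is equivalent to statement 1 of Theorem A.
* For $n=1,2$ it is equivalent to Π¹ₙ-CA₀. For $n\ge3$ it yields a Π¹₄-conservative extension of Π¹ₙ-CA₀.

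We also use Herbrand's theorem and the Π⁰₂-conservativity of IΣ₁ over PRA. In ACA₀ we use Ramsey's theorem for pairs, Kleene's normal form theorem, and the usual well-foundedness results for $\omega^X$ and for Kleene–Brouwer orders.

Ptykes, their normal forms and their completeness properties are due to Girard [9]. Our comparison rule extends the ϑ-function of Rathjen and Weiermann [12], as relativized by Freund [6]. Collapsing functions that bind variables appear in [15]. Section 4 is a minimal bad sequence argument in the style of Nash-Williams. Section 6 draws on Buchholz's Ω-rule [4] and Hilbert's substitution method.

## 2. Ptykes

We define by recursion the category $\mathcal K_n$, whose morphisms we call *embeddings*, and a partial order on embeddings with the same source and target. Every object $F$ has a countable set $|F|$ of *symbols*, and $F$ is *finite* if $|F|$ is. We fix one representative of each isomorphism type of finite objects and call these representatives *arities*.

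The category $\mathcal K_0$ has a single object $0$, with no symbols.

An object $F\in\mathcal K_{n+1}$ assigns to each symbol $\sigma$ an arity $\operatorname{ar}\sigma\in\mathcal K_n$. For each $A\in\mathcal K_n$ it also gives a linear order on the set of expressions
$$F(A)=\{\sigma[f]:\sigma\in|F|,\ f:\operatorname{ar}\sigma\to A\text{ an embedding}\}.$$
We require:

* **(P1)** For $g:A\to B$, the action $g(\sigma[f])=\sigma[gf]$ is strictly increasing.
* **(P2)** If $f\le f'$, then $\sigma[f]\le\sigma[f']$.

Symbols of equal arity are linearly ordered by comparing the expressions $\sigma[\mathrm{id}]$. An embedding $\eta:F\to G$ is an arity-preserving map on symbols such that $\sigma[f]\mapsto\eta(\sigma)[f]$ is strictly increasing for every $A$. We put $\eta\le\eta'$ if $\eta(\sigma)\le\eta'(\sigma)$ for all $\sigma$.

Thus $\mathcal K_1$ consists of the countable linear orders, and $\mathcal K_2$ of Girard's predilators. Composition of embeddings is monotone in both arguments. Every set of symbols determines a subobject, and an embedding is an isomorphism onto a subobject. Finite objects are rigid, because embeddings preserve arities and the order among symbols of equal arity.

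**Coding.** The *support* of $\sigma[f]$ is the range of $f$. By (P1), the comparison of $\sigma[f]$ with $\tau[g]$ depends only on $\sigma$, $\tau$ and the isomorphism type of $(\operatorname{ran}f\cup\operatorname{ran}g,f,g)$. By induction on the level, there are only finitely many such types for given $\sigma,\tau$. So an object is given by a finite comparison table for each pair of symbols. The axioms involve at most three expressions at a time. Hence finite objects are coded by numbers and can be recognized primitive recursively. Arbitrary objects are coded by sets.

**Cumulativity.** We identify $\mathcal K_0$ with the empty linear order. For $n\ge1$ we identify $\mathcal K_n$ with the objects of $\mathcal K_{n+1}$ whose arities all lie in $\mathcal K_{n-1}$, as follows. Write $A{\restriction}k$ for the largest subobject of $A$ in $\mathcal K_k$. Every embedding into $A$ from an object of $\mathcal K_k$ lands in $A{\restriction}k$. So $F\in\mathcal K_{k+1}$ extends uniquely to arguments of any level by $F(A)=F(A{\restriction}k)$.

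**Sums.** Finite sums and ω-sums are defined pointwise, by $(F+G)(A)=F(A)+G(A)$. The two inclusions $j_1,j_2:B\to B+B$ satisfy $j_1\le j_2$. We usually suppress the inclusion $C\to C+B$ from the notation.

**Functors as objects.** Let $\Phi$ be a functor from $\mathcal K_n$ to countable linear orders with the following two properties.

* It is *monotone*: $g\le g'$ implies $gu\le g'u$.
* It *has supports*: each $u\in\Phi(A)$ comes from the subobject on a finite set $\operatorname{supp}u\subseteq|A|$, and $\operatorname{supp}(gu)=g[\operatorname{supp}u]$.

Then we regard $\Phi$ as an object of $\mathcal K_{n+1}$. Its symbols are the pairs $(a,u)$ with $a$ an arity, $u\in\Phi(a)$ and $\operatorname{supp}u=|a|$. By rigidity, each element of $\Phi(A)$ equals $fu$ for exactly one such pair and one $f:a\to A$.

**Goodness.** The object $0\in\mathcal K_0$ is *good*. An object $F\in\mathcal K_{n+1}$ is *good* if $F(A)$ is a well-order for every good $A\in\mathcal K_n$. Goodness in $\mathcal K_n$ is a Π¹ₙ property.

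**Lemma 2.1 (ACA₀, for each fixed level).** Subobjects, finite sums and ω-sums of good objects are good. Goodness does not depend on the level at which an object is viewed. Finite objects are good.

*Proof.* The first claim is immediate. The second follows by induction from the first and the equation $F(A)=F(A{\restriction}k)$.

For the third we use induction on the level. Finite linear orders are good. Let $F\in\mathcal K_{n+1}$ be finite, where $n\ge1$, and let $A\in\mathcal K_n$ be good. The symbols of $A$ of a fixed arity $c$ are well-ordered: they embed in $A(c)$, and $c$ is good by induction.

An infinite descending sequence in $F(A)$ would have a subsequence $\sigma[f_0]>\sigma[f_1]>\cdots$. By (P2), for all $i<j$ there is $x\in|\operatorname{ar}\sigma|$ with $f_j(x)<f_i(x)$. Ramsey's theorem then gives an infinite descending sequence of symbols of $A$ of one arity, a contradiction. ∎

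Self-application $G\mapsto G(G)$ is a functor on $\mathcal K_n$, with action $\sigma[f]\mapsto\eta(\sigma)[\eta f]$ and supports $\{\sigma\}\cup\operatorname{ran}f$. It is monotone by (P2), and good by Lemma 2.1.

As usual, $X\cdot\omega$ is the sum of ω copies of $X$, and $\omega^X$ is the lexicographic order on finite sums $\omega^{x_1}+\dots+\omega^{x_l}$ with $x_1\ge\dots\ge x_l$. These operations preserve monotonicity, supports and well-foundedness. So ACA₀ proves that $H_n$ is a good object of $\mathcal K_{n+1}$.

## 3. The collapse

Fix $n\ge1$ and $H\in\mathcal K_{n+1}$. For $E\in\mathcal K_{n+1}$ and $C\in\mathcal K_n$, define the *shift* $E_C\in\mathcal K_n$ by
$$E_C(B)=E(C+B)\qquad(B\in\mathcal K_{n-1}).$$
Its symbols are the pairs $(b,u)$ where $b\in\mathcal K_{n-1}$ is an arity, $u\in E(C+b)$ and $|b|\subseteq\operatorname{supp}u$. One can think of $u$ as a term with bound variables $b$. An embedding $g:C\to C'$ induces an embedding $E_g:(b,u)\mapsto(b,(g+\mathrm{id})u)$, monotonically in $g$.

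Hence $C\mapsto H(C+E_C)$ is a monotone functor. The *subterms* of $t\in H(C+E_C)$ are the symbols $(b,u)$ of $E_C$ in its support. The functor has supports: take the symbols of $C$ in the support of $t$, together with the symbols of $C$ in the supports of the subterms of $t$.

**Proposition 3.1.** There is an object $E=\Theta H\in\mathcal K_{n+1}$ with the following properties.

1. $E(C)$ and $H(C+E_C)$ have the same elements, and embeddings act on them in the same way. Write $<$ for the order of the former and $\lhd$ for the order of the latter.
2. Each element has a finite *height*, which is invariant under embeddings and exceeds the heights of its subterms.
3. We have $s<t$ if and only if one of the following holds, where comparisons with a subterm of arity $b$ take place in $E(C+b)$:
   * (i) $s\lhd t$, and $u<t$ for every subterm $(b,u)$ of $s$;
   * (ii) $s\le v$ for some subterm $(b,v)$ of $t$.
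4. If $(b,v)$ is a subterm of $t$, then $v<t$ in $E(C+b)$.

*Proof.* We build objects $0=E^0\subseteq E^1\subseteq\cdots$. Let $E^{k+1}(C)$ have the elements of $H(C+E^k_C)$, with the same action and supports. By induction these include the elements of $E^k(C)$. The height of an element is the first stage at which it appears.

Define $<$ on $E^{k+1}(C)$ by rule 3, using recursion on the sum of the heights, simultaneously for all $C$. The same induction shows that embeddings preserve and reflect $<$, and that $<$ extends the order of $E^k$. It remains to show that $E^{k+1}$ is an object that satisfies property 4.

*Transitivity.* Suppose $r<s<t$, and use induction on the sum of the three heights. If $s\le v$ for a subterm $v$ of $t$, then $r<v$ by induction, so $r<t$. Otherwise $s<t$ holds by (i). If now $r\le u$ for a subterm $u$ of $s$, then $r\le u<t$, and induction gives $r<t$. In the remaining case $r<s$ also holds by (i). Then $r\lhd t$, and every subterm $w$ of $r$ satisfies $w<s<t$, hence $w<t$. So $r<t$.

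*Comparability.* Suppose $s\lhd t$. If all subterms of $s$ are below $t$, then $s<t$. Otherwise, induction on the sum of the heights gives $t\le u$ for some subterm $u$ of $s$, so $t<s$.

*Property 4.* Let $v_1,v_2\in E^k(C+b+b)$ be the images of $v$ that use the first and the second copy of $b$. Then $v_1\le v_2$, because $E^k$ is monotone. The image of $t$ in $E^{k+1}(C+b)$ has the subterm $(b,v_2)$. Clause (ii), applied over $C+b$, gives $v<t$.

*Irreflexivity.* If $t<t$, then $t\le v$ for a subterm $v$ of $t$. Property 4 and transitivity give $v<v$, which is impossible in $E^k$.

*Monotonicity.* Let $g\le g'$ and $gt\ne g't$. Then $gt\lhd g't$. For every subterm $(b,u)$ of $t$, monotonicity of $E^k$ and property 4 give $(g+\mathrm{id})u\le(g'+\mathrm{id})u<g't$. So $gt<g't$ by (i).

Finally put $E=\bigcup_kE^k$. Property 1 holds because supports are finite. ∎

**Effectivity.** A term is a finite tree labelled by symbols of $H$ and finite maps. To recognize or compare terms, one needs the tables of the $H$-symbols occurring in them, and finitely many further comparisons. These can be listed in advance. Each has a lexicographically smaller pair (maximum height, sum of heights), and the possible pairs have order type ω.

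So the finite subobject of $\Theta H$ on given symbols is computed primitive recursively from the finite subobject of $H$ on the symbols occurring in them. It follows that $O_{n,m}$ is primitive recursive, uniformly in $n$ and $m$.

## 4. Well-foundedness

*Proof of Theorem A, 1⇒2.* Let $H\in\mathcal K_{n+1}$ and $C\in\mathcal K_n$ be good, and put $E=\Theta H$. Suppose $E(C)$ has an infinite descending sequence. Fix a countable coded $\beta_n$-model $M$ containing $H$ and $C$.

We choose good objects $B_i\in\mathcal K_{n-1}$ and terms $t_i\in E(C+B_0+\dots+B_i)$. A *candidate at step $i$* is a good $B\in\mathcal K_{n-1}$ together with an infinite descending sequence in
$$E(C+B_0+\dots+B_{i-1}+B)$$
whose first term is below $t_{i-1}$ if $i>0$. Choose a candidate whose first term has least height. Call its object $B_i$ and its first term $t_i$. Candidates always exist: take $B=0$ with the given sequence, or with the tail of the sequence chosen at the previous step.

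The existence of a candidate with a first term of given height is a Σ¹ₙ statement, so it is absolute for $M$. We may therefore make each choice inside $M$, taking the least index. The recursion is then arithmetical in the code of $M$, and each choice is minimal among all candidates.

The sum $A=\sum_iB_i$ is good, and $t_0>t_1>\cdots$ in $E(C+A)$. Let $D\subseteq E_{C+A}$ be the subobject whose symbols are the subterms of the $t_i$.

**Claim.** If $B\in\mathcal K_{n-1}$ is good, then no element of $D(B)$ begins an infinite descending sequence in $E(C+A+B)$.

Such an element has the form $(\mathrm{id}+f)u$, where $(b,u)$ is a subterm of some $t_i$ and $f:b\to B$. By Proposition 3.1 it is below $t_i$ and has smaller height. The sequence, together with the good object $(\sum_{j\ge i}B_j)+B$, would thus be a better candidate at step $i$. This proves the claim.

By the claim, $D$ is good. So $H(C+A+D)$ is well-ordered by $\lhd$, and it contains every $t_i$.

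Suppose $t_{i+1}\le u$ for a subterm $(b,u)$ of $t_i$. Then $u>t_{i+2}>t_{i+3}>\cdots$ in $E(C+A+b)$. Since the finite object $b$ is good, this contradicts the claim. Hence every inequality $t_{i+1}<t_i$ holds by clause (i). So $t_{i+1}\lhd t_i$ for all $i$, a contradiction. ∎

The implication 2⇒3 is trivial. For Theorem B(1), apply 1⇒2 to $H_n$ a total of $m$ times, and then use the conservation theorem quoted in Section 1.

## 5. Rankings and certificates

### Rankings

Let $G\in\mathcal K_k$. A *value* over $G$ is an arity $b\in\mathcal K_{k-1}$ together with an element $\sigma[f]\in G(b)$. We say that $\sigma$ *occurs* in this value. There are no values if $k=0$. A *letter* is a finite tuple of numbers and values, and a *word* is a finite sequence of letters. Embeddings $\eta:G\to G'$ act on words by $\sigma[f]\mapsto\eta(\sigma)[f]$.

A *tree system* $S$ of level $k$ assigns to each $G\in\mathcal K_k$ a nonempty tree $S(G)$ of words over $G$, such that
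$$\tau\in S(G)\iff\eta\tau\in S(G')\qquad\text{for all }\eta:G\to G'.$$
Write $\tau^-$ for the parent of a nonempty node $\tau$.

A *ranking* of $S$ in $F\in\mathcal K_{k+1}$ is a family of maps $\rho:S(G)\to F(G)$ that is *natural*, meaning $\rho(\eta\tau)=\eta\rho(\tau)$, and satisfies $\rho(\tau)<\rho(\tau^-)$. By naturality, every symbol in $\operatorname{supp}\rho(\tau)$ occurs in $\tau$. The ranking is *faithful* if, conversely, every symbol of arity $0$ that occurs in $\tau$ belongs to $\operatorname{supp}\rho(\tau)$.

**Lemma 5.1 (ACA₀).** If $S(G)$ has no infinite branch for any good $G\in\mathcal K_k$, then $S$ has a faithful ranking in a good object of $\mathcal K_{k+1}$.

*Proof.* Put numbers before values. Order values first by the code of $b$ and then by the order of $G(b)$. Order letters by length and then lexicographically. For good $G$ this is a well-order, because all arities $b$ are good.

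Let $F(G)$ be $S(G)$ with the Kleene–Brouwer order, and let the support of a node be the set of symbols occurring in it. If $\eta\le\eta'$, then $\eta\tau$ is entrywise at most $\eta'\tau$, so $F$ is monotone. Thus $F$ is a good object, and the identity is a faithful ranking. ∎

A *shape* of level $k$ is a pair $(b,w)$, where $b\in\mathcal K_k$ is an arity and $w$ is a word over $b$ in which every symbol of $b$ occurs. Enumerate the shapes primitive recursively and without repetition as $(b_j,w_j)$, so that $|w_j|\le j$. In particular $(b_0,w_0)=(0,\varnothing)$. Every word over $G$ is $fw_j$ for a unique $j$ and a unique $f:b_j\to G$.

A ranking of $S$ in $F$ is therefore coded by a sequence $c$, through the equation $\rho(fw_j)=fc(j)$. The conditions on $c$ are:

* **(R1)** $c(j)\in F(b_j)$ if $w_j\in S(b_j)$, and $c(j)$ is the number $0$ otherwise.
* **(R2)** $c(j)<fc(j')$ whenever $w_j\in S(b_j)$ and $w_j^-=fw_{j'}$.

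### Certificates

The variables $x,y,z$ now range over functions $\mathbb N\to\mathbb N$. Formulas may contain number parameters.

* A $P_0$ formula has the form $\forall l\,R(\vec z{\restriction}(l+1))$ with $R$ elementary.
* A $P_{k+1}$ formula has the form $\neg\exists x\,\chi(\vec z,x)$ with $\chi\in P_k$.

By the normal form theorem, every $\Sigma^1_{k+1}$ formula is equivalent over ACA₀ to one of the form $\exists x\,\chi$ with $\chi\in P_k$.

For $\psi\in P_k$ we define "$c$ *certifies* $\psi(\vec z)$ in $G$ up to $l$". This relation depends only on $c{\restriction}l$, $\vec z{\restriction}l$ and $G{\restriction}k$. It is invariant under embeddings, persists when $l$ decreases, and always holds for $l=0$.

For $k=0$, it means that $c{\restriction}l$ consists of zeros and that $R(\vec z{\restriction}(j+1))$ holds for all $j<l$.

Now let $\psi=\neg\exists x\,\chi$ with $\chi\in P_k$. Let $Q_{\chi,\vec z}$ be the tree system of level $k$ whose nodes over $B$ are the pairs $(x{\restriction}l,d{\restriction}l)$, read as words, such that $d$ certifies $\chi(\vec z,x)$ in $B$ up to $l$. We say that $c$ certifies $\psi(\vec z)$ in $G$ up to $l$ if it satisfies (R1) and (R2), for indices $j,j'<l$, as a ranking of $Q_{\chi,\vec z}$ in $G{\restriction}(k+1)$. Only $\vec z{\restriction}l$ matters here, since $|w_j|\le j$.

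A *certificate* certifies up to every $l$. The following observation will be used twice.

> **(†)** Suppose $c$ certifies $\neg\exists x\,\chi(\vec z,x)$ in $G$, and $d$ certifies $\chi(\vec z,y)$ in $B$. Then the ranks that $c$ assigns to the nodes $(y{\restriction}l,d{\restriction}l)$ strictly decrease in $G(B)$. For finite initial segments of $c$ and $d$, this holds as far as the required entries are present.

**Lemma 5.2 (ACA₀).** A formula $\psi(\vec z)\in P_k$ is true if and only if it has a certificate in a good object.

*Proof.* The case $k=0$ is trivial. Let $\psi=\neg\exists x\,\chi$, and assume the lemma for $\chi$.

Suppose $\psi$ is true. By the induction hypothesis, $Q_{\chi,\vec z}(B)$ has no infinite branch for any good $B$. Lemma 5.1 then provides a certificate in a good object.

Suppose $\psi$ is false. Then some $\chi(\vec z,y)$ has a certificate in a good $B$. By (†), $\psi$ has no certificate in a good $G$. ∎

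## 6. The elimination lemma

Fix $n\ge1$ and a tree system $S$ of level $n$. Suppose we are given *tasks* $\chi_i(\vec z_i,x)$ for $i\in\mathbb N$, each in some $P_k$ with $k<n$. The parameters $\vec z_i$ may depend on a branch of $S$ and on the answers to earlier tasks, as specified below.

We define a tree system $S^+$ of level $n$. An infinite branch of $S^+(G)$ consists of a branch of $S(G)$ and, for each $i$, a *column* $(\varepsilon(i),x_i,c_i)$ of one of two kinds:

* $\varepsilon(i)=1$, and $c_i$ certifies $\chi_i(\vec z_i,x_i)$ in $G$;
* $\varepsilon(i)=0$, $x_i$ is constantly zero, and $c_i$ certifies $\neg\exists x\,\chi_i(\vec z_i,x)$ in $G$.

More precisely, a node of length $l$ consists of a node of $S(G)$ of length $l$ and, for each $i<l$, the data
$$\varepsilon(i),\qquad x_i{\restriction}(l-i-1),\qquad
\begin{cases}c_i{\restriction}(l-i-1)&\text{if }\varepsilon(i)=1,\\ c_i{\restriction}(l-i)&\text{if }\varepsilon(i)=0.\end{cases}$$
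Each $c_i$ must certify up to the displayed length. The data added at each step form one letter.

Our requirement on the parameters is that $\vec z_i{\restriction}(l-i)$ be computed, coherently in $l$, from the numerical entries of the $S$-node and from the displayed parts of the $x_j$ with $j<i$.

**Lemma 6.1.** If $S^+$ has a faithful ranking $\rho$ in $H\in\mathcal K_{n+1}$, then $S$ has a faithful ranking in $\Theta H$. It is primitive recursive in the given data.

The idea is to manufacture the negative certificates. An attempt to solve task $i$ is ranked by the collapsed rank of the node that pursues that attempt.

*Proof.* Put $E=\Theta H$. A *skeleton* over $C\in\mathcal K_n$ is defined like a node of $S^+(C)$, except that the $c_i$ with $\varepsilon(i)=0$, and the conditions on them, are omitted.

Say that one skeleton *precedes* another if it is shorter, or if it has the same length and a lexicographically earlier bit string, where $1$ comes before $0$. The finite bit strings have order type ω in this ordering.

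Let $\tau$ be a skeleton of length $l$ over $C$, and let $i<l$ with $\varepsilon(i)=0$. Write $Q_i=Q_{\chi_i,\vec z_i}$. For $w\in Q_i(B)$ with $|w|\le l-i-1$, define a skeleton $\tau[i,w]$ over $C+B$, of length $i+1+|w|$, as follows.

* Its $S$-node and its columns $j<i$ are those of $\tau$, truncated.
* Its column $i$ has bit $1$ and content $w$, placed over the summand $B$.
* All later bits are $0$.

This is a skeleton, because the parameters of a task do not depend on its own column or on later ones. It precedes $\tau$. The construction is natural in $C$ and $B$. If $w\ne\varnothing$, the parent of $\tau[i,w]$ is $\tau[i,w^-]$.

By recursion on precedence, simultaneously for all $C$, we define a node $\tau^*\in S^+(C+E_C)$ and a term $r(\tau)\in E(C)$. To obtain $\tau^*$, view $\tau$ over $C+E_C$ and fill in the missing certificates by
$$c_i(j)=r(\tau[i,w_j])\in E(C+b_j)=E_C(b_j)\qquad(j<l-i,\ w_j\in Q_i(b_j)).$$
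Here $(b_j,w_j)$ are the shapes of the level of $Q_i$, and the remaining entries are $0$. Then put
$$r(\tau)=\rho(\tau^*)\in H(C+E_C),$$
regarded as an element of $E(C)$.

Along the recursion we prove three statements:

* (a) $\tau^*$ is a node of $S^+(C+E_C)$;
* (b) $r(g\tau)=g\,r(\tau)$ for every embedding $g$;
* (c) $r(\tau)<r(\tau^-)$ if $\tau$ is nonempty.

For (a), only (R2) needs checking. Suppose $w_j^-=fw_{j'}$. The induction hypotheses (c) and (b) give
$$r(\tau[i,w_j])<r(\tau[i,w_j^-])=(\mathrm{id}+f)\,r(\tau[i,w_{j'}]),$$
which is the required inequality.

For (b), the induction hypothesis gives $(g\tau)^*=(g+E_g)\tau^*$. Now use the naturality of $\rho$.

For (c), note that $\tau^-[i,w]=\tau[i,w]$ whenever the left side is defined. So $(\tau^-)^*$ is the parent of $\tau^*$, and therefore $r(\tau)\lhd r(\tau^-)$. By clause (i) of Proposition 3.1, it remains to show that every subterm of $r(\tau)$ is below $r(\tau^-)$.

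Such a subterm $(b',u)$ occurs in $\tau^*$. So it is the symbol of one of the inserted values, that is, $r(\tau[i,w])=(\mathrm{id}+f)u$ for some $f:b'\to b$. It therefore suffices to show that $r(\tau[i,w])<r(\tau^-)$ in $E(C+b)$.

*Case $i=l-1$.* Then $w=\varnothing$, and $\tau[i,\varnothing]$ is a child of $\tau^-$ that precedes $\tau$. The induction hypothesis applies.

*Case $i<l-1$.* Repeated use of the induction hypothesis gives $r(\tau[i,w])\le r(\tau[i,\varnothing])$. The right side is the entry $c_i(0)$ of $(\tau^-)^*$, and its symbol has arity $0$. By faithfulness it is a subterm of $r(\tau^-)$. So it is below $r(\tau^-)$ by Proposition 3.1(4).

This proves (c).

Finally, identify each node of $S(C)$ with the skeleton over it whose bits are all $0$. Then $r$ is a ranking of $S$ in $E$. A symbol of $C$ of arity $0$ that occurs in $\tau$ also occurs in $\tau^*$, so it belongs to the support of $r(\tau)$. Thus $r$ is faithful. ∎

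*Proof of Theorem A, 3⇒1.* We prove strong dependent choice for a formula $\eta\in\Sigma^1_n$. Let the function $p$ code its set parameters. Let $S(G)$ be the tree of initial segments of $p$, for every $G$.

Regard a function $x$ as coding a set $Y(x)$ and an auxiliary function. Put $z_i(l)=\langle x_0(l),\dots,x_{i-1}(l)\rangle$, and let $Z^i$ be the join of $Y(x_0),\dots,Y(x_{i-1})$. The normal form theorem gives $\chi\in P_{n-1}$ such that
$$\eta(i,Z^i,Y)\iff\exists x\,\big(Y(x)=Y\wedge\chi(i,p,z_i,x)\big).$$
Let task $i$ be $\chi(i,p,z_i,x)$. The requirement on parameters is met.

Suppose $S^+(G)$ has no infinite branch for any good $G$. By Lemmas 5.1 and 6.1, $S$ has a ranking in $\Theta H$ for some good $H$. The branch $p$ then gives an infinite descending sequence in $(\Theta H)(0)$, contrary to statement 3.

So $S^+(G)$ has an infinite branch for some good $G$. By Lemma 5.2, each $x_i$ on this branch solves task $i$ whenever that task has a solution. Hence $(Z)_i=Y(x_i)$ witnesses strong dependent choice. ∎

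## 7. The upper bound

Fix $n\ge1$ and a nonempty elementary tree $W$. We first show that, if $W$ is provably well-founded, finitely many rounds of tasks force two certificates to conflict as in (†). Lemma 6.1 then removes the rounds one at a time.

### Stages

Put $S_0(G)=W$ and $S_s=S_{s-1}^+$ for $s\ge1$, with tasks as follows.

The branch through $W$ has the *name* $z$, of stage $0$. The bit sequence and the witnesses added at stage $s$ have the names $\varepsilon_s$ and $x_{s,i}$. At stage $s$, the task number $i$ is read as a code for a formula $\chi\in P_k$ with $k<n$, together with values for its number parameters and names of stages below $s$ for its function parameters. Numbers that are not codes denote a fixed trivial task.

We use an elementary coding in which $i>j$ whenever task $i$ mentions a name $x_{s',j}$. This ensures the requirement on parameters.

### A universal theory

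We define a universal first-order theory $U$. It has symbols for the elementary functions and, for each $s$, a unary function symbol $N_s$. The intended value $N_s(l)$ codes the initial segments of all named sequences that are present in a node of $S_s$ of length $l$.

A *derived sequence* has the form
$$y(e)=t(\vec v,e,N_s(g(\vec v,e)))$$
with $t,g$ elementary. Named sequences are derived. The initial segment $y{\restriction}l$ is given by a term with a single call to $N_s$, at the argument $\max_{e<l}g(\vec v,e)$.

Let $\vec p$ be a list of names of stages below $s$, and let $i$ be the number of the task $\chi(\vec p,x)$. We write
$$[\exists x\,\chi(\vec p,x)]_s\quad\text{for}\quad\varepsilon_s(i)=1,\qquad\qquad x_s^{\chi,\vec p}\quad\text{for}\quad x_{s,i}.$$

In the following axiom schemes, formulas and stages are fixed, while number parameters and column indices are universally quantified. In each bracket, the subscript exceeds the stages of the names inside.

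**(U1)** The universal axioms of elementary arithmetic. Moreover, $N_s(l)$ has the intended format and restricts to $N_{s'}(l')$ for $s'\le s$ and $l'\le l$; and $z{\restriction}l\in W$.

**(U2)** For $\chi\in P_0$ with matrix $R$:
$$[\exists x\,\chi(\vec p,x)]_s\to R\big(\vec p{\restriction}(l+1),\,x_s^{\chi,\vec p}{\restriction}(l+1)\big).$$

**(U3)** For such $\chi$ and each derived sequence $y$:
$$\neg[\exists x\,\chi(\vec p,x)]_s\to\neg R\big(\vec p{\restriction}(\mu+1),\,y{\restriction}(\mu+1)\big).$$
Here $\mu$ is a new function symbol for this axiom, applied to all its number variables.

**(U4)** For $\chi(\vec z,x)=\neg\exists y\,\xi(\vec z,x,y)$ in $P_k$, where $1\le k<n$, and each name $q$:
$$[\exists x\,\chi(\vec p,x)]_s\to\neg[\exists y\,\xi(\vec p,x_s^{\chi,\vec p},y)]_{s'},$$
$$\neg[\exists x\,\chi(\vec p,x)]_s\to[\exists y\,\xi(\vec p,q,y)]_{s'}.$$

**Lemma 7.1.** If Π¹ₙ-CA₀ proves that $W$ has no infinite branch, then $U$ is inconsistent.

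*Proof.* Suppose $\mathfrak N\models U$. Let $\mathcal F$ be the set of named functions, with standard stages and with column indices from $\mathfrak N$. Let function quantifiers range over $\mathcal F$.

*The bits are correct.* We claim that for $\chi\in P_k$ with $k<n$,
$$(\mathfrak N,\mathcal F)\models\exists x\,\chi(\vec p,x)\iff[\exists x\,\chi(\vec p,x)]_s,$$
and that $x_s^{\chi,\vec p}$ is a witness when these hold. For $k=0$ this follows from (U2) and (U3). For the induction step, if the bit is $1$, the first axiom of (U4) shows that $x_s^{\chi,\vec p}$ is a witness. If the bit is $0$, the second axiom shows that no $q\in\mathcal F$ is a witness.

*Closure.* By (U3) and (U2), if a derived sequence satisfies a $P_0$ condition with parameters in $\mathcal F$, then so does a member of $\mathcal F$. Hence a derived sequence that is uniquely determined by such a condition belongs to $\mathcal F$. Any condition $\forall e\,\theta$ with $\theta$ quantifier-free can be put in $P_0$ form, by saying that no counterexample is visible from initial segments.

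In particular $\mathcal F$ contains the constant functions. It also contains $e\mapsto\varepsilon_s(i(e))$, where $i(e)$ is the number of the task $\chi(e,\vec p,x)$. By the correctness of the bits, we obtain:

> (∗) For $\chi\in P_k$ with $k<n$, the characteristic function of $\{e:\exists x\,\chi(e,\vec p,x)\}$ is in $\mathcal F$.

Apply (∗) to tasks of the form $\theta(e,x(0))$, and iterate. This shows that $\mathcal F$ contains the characteristic function of every predicate that is arithmetical in members of $\mathcal F$.

Let $\mathcal S$ consist of the sets with characteristic functions in $\mathcal F$. These sets satisfy induction, because their initial segments are coded in $\mathfrak N$. So $(\mathfrak N,\mathcal S)\models\mathrm{ACA}_0$, and every member of $\mathcal F$ has its graph in $\mathcal S$.

Conversely, suppose a total function $f$ has its graph $X$ in $\mathcal S$. Let $i(e)$ be the number of the task $\langle e,x(0)\rangle\in X$. Then $f(e)=x_{s,i(e)}(0)$ for a suitable $s$, so $f$ is derived. It is determined by the condition $\forall e\,\langle e,x(e)\rangle\in X$, so $f\in\mathcal F$.

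Thus $\mathcal F$ is exactly the class of functions of $(\mathfrak N,\mathcal S)$. The normal form theorem and (∗) now give Σ¹ₙ-comprehension. So $(\mathfrak N,\mathcal S)$ is a model of Π¹ₙ-CA₀ in which $z$ is an infinite branch of $W$, a contradiction. ∎

By Herbrand's theorem, if $U$ is inconsistent, then some finite set $\Delta$ of closed instances of its axioms is inconsistent.

**Lemma 7.2.** Let $\Delta$ be such a set. Let $m$ bound all stages involved in $\Delta$, including those in the axioms belonging to its μ-symbols. Then $S_m$ has a faithful primitive recursive ranking in $H_n$.

*Proof.* List the closed terms occurring in $\Delta$, subterms first, and let $K$ be their number. We describe a procedure that reads a node $\tau\in S_m(G)$ by *requesting* initial segments. It *stalls* when it requests a length greater than $|\tau|$.

The procedure runs through phases $K,K-1,\dots,0$. During each phase it keeps a *mark* in $G(G)+1$, which starts at the top element $\top$. Phases $K,\dots,1$ evaluate the listed terms in turn.

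* An elementary function is evaluated without a request.
* A term $N_s(l)$ is evaluated with one request.
* For a μ-term, request the bit of the task in its axiom (U3). If the bit is $1$, return $0$. Otherwise that column contains part of a certificate $c$ for $\neg\exists x\,\chi(\vec p,x)$. Then do the following for $l=0,1,\dots$. Request the data needed for $\vec p{\restriction}(l+1)$ and $y{\restriction}(l+1)$. If $R$ fails on them, return $l$. If it holds, then $y{\restriction}(l+1)$, paired with zeros, is a node of $Q_{\chi,\vec p}$. Request the entry of $c$ that ranks this node, and make its rank the new mark.

By (†), the mark strictly decreases each time it is reset.

Suppose these phases are completed. The computed values define partial interpretations of the symbols $N_s$ and $\mu$ on $\mathbb N$, which we extend arbitrarily. All instances of (U1)–(U3) in $\Delta$ are then true. For (U1) and (U2) this holds because $\tau$ is a node, and for (U3) it holds by construction. Hence some instance of (U4) in $\Delta$ is false. Take the first one.

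If it is of the first kind, two columns of $\tau$ contain parts of certificates for
$$\neg\exists y\,\xi(\vec p,x_s^{\chi,\vec p},y)\qquad\text{and}\qquad\xi(\vec p,x_s^{\chi,\vec p},q'),$$
where $q'$ is the witness in the second column. If it is of the second kind, two columns contain parts of certificates for
$$\neg\exists x\,\chi(\vec p,x)\qquad\text{and}\qquad\chi(\vec p,q).$$
In both cases we are in the situation of (†), with $B=G$.

Phase $0$ follows the resulting descending sequence forever. It repeatedly requests the next node, requests the entry that ranks it, and makes that rank the new mark.

The lengths requested in each loop tend to infinity, so the procedure stalls on every finite $\tau$. Between consecutive changes of phase or mark it makes at most three requests. At the stall, record:

* the phase $\kappa$ and the mark $v$;
* the number $a$, equal to $3$ minus the number of requests made since the last change of phase or mark;
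* the number $d$, equal to the requested length minus $|\tau|$.

Suppose $\tau$ is extended by one letter. If the procedure stalls at the same request, then $d$ decreases. If it proceeds to a later request, then $(\kappa,v,a)$ decreases lexicographically. In both cases $(\kappa,v,a,d)$ decreases lexicographically.

Write $(j,v)$ for $v$ in the $j$-th copy of $G(G)+1$. Let $\sigma_1>\dots>\sigma_e$ be the symbols of arity $0$ occurring in $\tau$, viewed as elements of $G(G)$. Put
$$\rho(\tau)=\omega^{(\kappa+3,v)}+\omega^{(2,\top)}\cdot a+\omega^{(1,\top)}\cdot d+\omega^{(0,\sigma_1)}+\dots+\omega^{(0,\sigma_e)}\in H_n(G).$$
Then $\rho(\tau)<\rho(\tau^-)$, and the last summands ensure faithfulness. The course of the procedure depends only on numerical entries and on shapes, which embeddings preserve. The marks commute with embeddings. So $\rho$ is natural. ∎

*Proof of Theorem B.* Part 1 was proved in Section 4. For part 2, Lemmas 7.1 and 7.2 give a faithful ranking of some $S_m$ in $H_n$. Applying Lemma 6.1 a total of $m$ times gives a ranking of $S_0$ in $\Theta^mH_n$. At $G=0$ this is the required map $r:W\to O_{n,m}$.

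The map $r$ is primitive recursive uniformly in $\Delta$. Indeed, on a node of length $l$, all recursive calls at all stages are on nodes of length at most $l$. Their total number is therefore bounded primitive recursively in $l$ and $m$.

Given $\Delta$, the verification consists of Proposition 3.1 and Lemmas 6.1 and 7.2. For the objects at hand, these need only induction on Π⁰₁ statements about finite objects. So the verification can be carried out in IΣ₁, and its conclusion is provable in PRA.

Finally, let $\prec$ be a primitive recursive order that is provably well-founded. Its finite descending sequences, with verifying computations attached, form a provably well-founded elementary tree of rank $\operatorname{otp}(\prec)$. So $\operatorname{otp}(\prec)\le\operatorname{otp}(O_{n,m})$ for some $m$. Together with part 1, this gives the ordinal of Π¹ₙ-CA₀. The result for Z₂ follows because Z₂ is the union of these theories. ∎

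Every Π¹₁ sentence is equivalent over ACA₀ to the well-foundedness of an elementary tree. So Theorem B also shows that Π¹ₙ-CA₀ and $\mathrm{ACA}_0+\{\mathrm{WO}(O_{n,m}):m\in\mathbb N\}$ have the same Π¹₁ theorems.

## 8. Iterated reflection and consistency

In this section $x$ and $y$ range over numbers.

*Proof of Theorem C(1).* The theory $T$ proves that first-order arithmetic has a truth set. By Theorem B(1), it also proves that each proper initial segment of $O$ is well-ordered. So for each fixed $\alpha$, it proves by transfinite induction that all axioms of $\mathrm{PRA}^k_\alpha$ are true. Thus $T$ contains $\mathrm{PRA}^k_\alpha$ and proves its consistency. This gives one inclusion. By Gödel's second incompleteness theorem, it also shows that no proper initial segment suffices.

Conversely, suppose $T\vdash\forall x\exists y\,\delta(x,y)$ with $\delta$ elementary. If $k=1$, the variable $y$ does not occur in $\delta$. Let $w_{x,l}$ be the sequence consisting of $x$ followed by $l$ zeros. Let $W$ consist of the empty sequence and those $w_{x,l}$ for which $\forall y<l\,\neg\delta(x,y)$. Then $T$ proves that $W$ is well-founded, so Theorem B gives a map $r:W\to O$ that is provably decreasing in PRA.

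Put $R_\alpha=\mathrm{PRA}+\mathrm{RFN}_{\Pi^0_k}(\mathrm{PRA}^k_\alpha)$, and consider the $\Pi^0_k$ formula
$$A(\alpha):\qquad\forall x,l\,\big(w_{x,l}\in W\wedge r(w_{x,l})=\alpha\to\exists y\,\delta(x,y)\big).$$
We show that PRA proves "$R_\alpha\vdash A(\alpha)$ for all $\alpha$". We use Schmerl's reflexive induction: by Löb's theorem, we may assume that this very statement is provable in PRA.

Now reason in $R_\alpha$, and take $x,l$ as in the premise of $A(\alpha)$. If $\delta(x,l)$ holds, we are done. Otherwise $w_{x,l+1}\in W$, and $\beta=r(w_{x,l+1})$ is below $\alpha$. By the assumption, $R_\beta\vdash A(\beta)$, so $\mathrm{PRA}^k_\alpha\vdash A(\beta)$. Reflection gives $A(\beta)$, and hence $\exists y\,\delta(x,y)$. This completes the reflexive induction.

Take $\alpha=r(\varnothing)$. The same reflection step, with $\beta=r(w_{x,0})$, shows that $R_\alpha\vdash\forall x\exists y\,\delta(x,y)$. Since $O$ has no greatest element, $R_\alpha$ is contained in some $\mathrm{PRA}^k_\gamma$. ∎

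*Proof of Theorem C(2).* Let $T'$ be PRA together with the stated scheme. Then $T'$ proves every Π⁰₂ theorem of $T$: in the notation above, a counterexample $x$ would make $l\mapsto r(w_{x,l})$ an infinite descending sequence.

Now let $W$ be the tree of all finite sequences of zeros. The proof of Lemma 7.1 needs only the completeness theorem and satisfaction relations for countable structures. It can therefore be carried out in Π¹₁-CA₀, uniformly in $n$. Hence $T$ proves that, if $T$ is inconsistent, there is an inconsistent finite set $\Delta$ for this tree $W$ (at some level $n$, in the case of Z₂).

This statement is Π⁰₂, so $T'$ proves it as well. Given such a $\Delta$, the uniform construction in the proof of Theorem B makes $l\mapsto r(0^l)$ an infinite primitive recursive descending sequence in $O$, with parameter $\Delta$. Thus $T'$ proves that $T$ is consistent. ∎
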